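\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\kl}{{\mathcal L}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\begin{document}

\title[Generic rank of tensors of order three]{Generic rank and secant varieties
of products of three projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a\le b\le c$. Abo, Ottaviani and Peterson conjectured that, apart from some
formats with $a=3$, all secant varieties of the Segre variety
$\PP^{a-1}\times\PP^{b-1}\times\PP^{c-1}$ have the expected dimension as long as
$c\le (a-1)(b-1)+2$. We prove this for all formats with $c\le(a-1000)\,b$. No
divisibility condition and no bound on $b/a$ is required, and the range is
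asymptotically optimal as $a\to\infty$. For these formats a general tensor has
rank $\lceil abc/(a+b+c-2)\rceil$, as conjectured by Friedland, and a general
tensor of rank at most $abc/(a+b+c-2)-1$ has a unique decomposition.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with the following question: given complex vector spaces
$A,B,C$ of dimensions $a\le b\le c$, what is the dimension of the closure
$\sigma_r$ of the set of tensors of rank at most $r$ in $A\otimes B\otimes C$,
and what is the rank of a general tensor? Counting parameters gives
\begin{equation}\label{exp}
\dim\sigma_r\le\min\{rd,\,abc\},\qquad d:=a+b+c-2 .
\end{equation}
The format $(a,b,c)$ is called {\em non--defective} if equality holds for all
$r$.

V.~Strassen \cite{Str} determined the generic rank asymptotically, and exactly
for formats subject to divisibility conditions. He also found the defective
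formats $(3,b,b)$, $b$ odd. The case $a=b=c$ was settled by T.~Lickteig
\cite{Lic}. The {\em unbalanced} formats, $c\ge(a-1)(b-1)+3$, are defective for
$a\ge2$ and completely understood (\cite{CGG,AOP}). H.~Abo, G.~Ottaviani and
C.~Peterson \cite{AOP} conjectured that $(3,4,4)$ is the only further defective
format; the corresponding conjecture for the generic rank was stated by
S.~Friedland \cite{Fri}. Computer calculations confirm this for $abc\le55000$
(\cite{VVM}). For arbitrary formats, A.~Taveira Blomenhofer and A.~Casarotti
\cite{BC} proved equality in (\ref{exp}) for $r$ outside an interval of length
about $2d$ around the critical value $abc/d$.

In section 3 we prove equality for {\em all} $r$ under the single hypothesis
\begin{equation}\label{hyp}
a\le b\le c\le(a-1000)\,b
\end{equation}
(Theorem \ref{main}). Because of the unbalanced formats, the number $1000$ cannot
be replaced by $1$. We do not obtain the whole conjecture: the balanced formats
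with $c>(a-1000)b$, in particular those with $a\le1000$, are not covered. The
constant has not been optimized.

The inductive method of \cite{AOP} splits a format into smaller ones, and to lose
nothing it needs the numbers of conditions to split exactly. We proceed
differently. We let the $r$ points collide in groups over the $a$ coordinate
points of $\PP(A)$. The first order terms of these collisions can be distributed
among the $a$ matrix slices with an accuracy of a single condition (section 2).
In each slice we are then left with subspaces given by Young diagrams in general
position. For these we deduce a maximal rank theorem from A.~Schofield's work
\cite{Sch} on general representations of quivers (section 1). Specializing and
colliding points are techniques from polynomial interpolation
(\cite{Hir,AH,Gal}), and torus degenerations were applied to secant varieties by
J.~Draisma \cite{Dra}. Spaces of linear maps respecting general flags are a
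standard tool in the work on Horn's problem (cf.~\cite{Bel}).

\section*{Notation and terminology}

All vector spaces are finite dimensional over $\C$.
\begin{itemize}
\item A {\em diagram} $\Lambda$ is a sequence of columns of heights
$l_1\ge\ldots\ge l_w\ge1$. It has {\em height} $l_1$, {\em width} $w$ and
$|\Lambda|=\sum l_i$ cells.
\item Given ordered bases $(f_l)$ of $V$ and $(g_i)$ of $W$, the {\em
realization} of $\Lambda$ is the subspace of $V\otimes W$ spanned by the
$f_l\otimes g_i$ with $i\le w$, $l\le l_i$. Realizations of several diagrams are
{\em general} if all the bases are chosen generally and independently.
\item Subspaces $T_j\subset Z$ have {\em maximal rank} if
$\dim\sum T_j=\min\{\sum\dim T_j,\dim Z\}$.
\item For $h\ge1$ with $th\in\mathbb Z$, we denote by $\Lambda_t(h)$ the diagram
with $th$ cells and $t$ columns, each of height $\lfloor h\rfloor$ or
$\lceil h\rceil$.
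\end{itemize}
Limits of subspaces are taken in the Grassmannian.

\section{Diagrams in general position}

\subsection{Formulation of the result}
Let $\dim V=m$ and $\dim W=n$. A column of height $m$ is called {\em full}.

\begin{theorem}[Maximal Rank Theorem]\label{box}
Let $H,L$ be positive integers, and let $\Lambda_1,\ldots,\Lambda_N$ be diagrams
of width at most $L$. Assume that they have altogether $F<n$ full columns, that
all other columns have height at most $H$, and that
\begin{equation}\label{boxc}
\frac Hm+\frac L{n-F}\le1 .
\end{equation}
Then general realizations of $\Lambda_1,\ldots,\Lambda_N$ in $V\otimes W$ have
maximal rank.
\end{theorem}

\subsection{A vanishing criterion}
For dimension vectors $p,q$ of a quiver without oriented cycles, put
$\langle p,q\rangle=\sum_ip_iq_i-\sum_{i\to j}p_iq_j$. For representations $M,M'$
with these dimension vectors,
$\langle p,q\rangle=\dim\operatorname{Hom}(M,M')-\dim\operatorname{Ext}^1(M,M')$.

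\begin{proposition}[{\cite[Theorem 5.4]{Sch}}]\label{schofield}
For a general pair $(M,M')$, the dimension of $\operatorname{Ext}^1(M,M')$ is the
maximum of $-\langle p',q\rangle$, taken over the dimension vectors $p'$ of the
subrepresentations of a general representation of dimension vector $p$.
\end{proposition}

In particular, $\operatorname{Hom}(M,M')$ vanishes if $\langle p,q\rangle=0$ and
$\langle p',q\rangle\ge0$ for all these $p'$.

\subsection{Proof of the Maximal Rank Theorem}
The full columns span $V\otimes W_0$ with $\dim W_0=F$, and the other columns
give general realizations in $V\otimes(W/W_0)$. So we may assume $F=0$. After
removing cells, or adding diagrams with one cell, we may also assume
$\sum|\Lambda_j|=mn$. We have to show that the realizations span $V\otimes W$.

Write the $j$-th realization as $\sum_{l=1}^HV_{j,l}\otimes W_{j,l}$, where
$V_{j,1}\subset\ldots\subset V_{j,H}$ and $W_{j,1}\supset\ldots\supset W_{j,H}$
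are general flags, $\dim V_{j,l}=l$, and $\dim W_{j,l}$ is the number of columns
of $\Lambda_j$ of height at least $l$. The annihilator of their sum is
$$\{\varphi:V\to W^*\mid\varphi(V_{j,l})\subset W_{j,l}^\perp\text{ for all }j,l\}
=\operatorname{Hom}(M,M').$$
Here $M=(V,V_{j,l})$ and $M'=(W^*,W_{j,l}^\perp)$ are general representations of
the star shaped quiver with $N$ arms of length $H$, oriented towards the centre.
For a subrepresentation $(S,S_{j,l})$ of $M$ one has
$$\langle p',q\rangle=n\dim S-\sum\dim S_{j,l}.$$
In this sum, and in those below, a pair $(j,l)$ occurs once for each column of
$\Lambda_j$ of height $l$. Thus $\langle p,q\rangle=0$, and by Proposition
\ref{schofield} it suffices to prove
\begin{equation}\label{stab}
\sum\dim(S\cap V_{j,l})\le n\dim S\qquad\text{for every subspace }S\subset V .
\end{equation}

Put $\theta=(\dim S)/m$, $\eta=H/m<1$ and
$\omega=\eta\theta+(1-\eta)(1-\theta)>0$. To a column $(j,l)$ attach the numbers
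$$\xi=l/m,\qquad s=\dim(S\cap V_{j,l})/m,\qquad\gamma=s(1-\xi-\theta+s).$$
The subspaces of dimension $\theta m$ which meet $V_{j,l}$ in dimension at least
$sm$ form a Schubert variety of codimension $\gamma m^2$ in a Grassmannian of
dimension $\theta(1-\theta)m^2$. Choose in each diagram a column with maximal
$\gamma$. The corresponding Schubert varieties are general translates and all
contain $S$, so their codimensions add up to at most $\theta(1-\theta)m^2$
(\cite{Kle}). Each diagram has at most $L$ columns, whence by (\ref{boxc})
\begin{equation}\label{codim}
\sum\gamma\le L\,\theta(1-\theta)\le(1-\eta)\,n\,\theta(1-\theta).
\end{equation}

The expression $\gamma-\omega s+\xi\eta\theta^2$ is an affine function of $\xi$.
It equals $s\eta(1-\theta)^2$ for $\xi=s$ and $(s-\eta\theta)^2$ for $\xi=\eta$.
Since $s\le\xi\le\eta$, it is non--negative. Summing over all columns and using
$\sum\xi=n$ and (\ref{codim}), we get
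$$\omega\sum s\le(1-\eta)n\theta(1-\theta)+n\eta\theta^2=\omega n\theta ,$$
which is (\ref{stab}).\qed

\section{Collisions}

\subsection{Formulation of the result}
Let $A'$ be a vector space with a basis $(e_\alpha)$, and let $X,Y$ be vector
spaces of dimension $t$. To distinct vectors $\delta_1,\ldots,\delta_t\in A'$ and
bases $(v_i)$ of $X$, $(w_i)$ of $Y$ we associate the subspace
\begin{equation}\label{G}
G=\bigoplus_iA'\otimes v_i\otimes w_i\ \oplus\
\bigoplus_{p\ne i}\C\,(\delta_p-\delta_i)\otimes v_p\otimes w_i
\end{equation}
of $A'\otimes X\otimes Y$. Let $\kl(A';X,Y)$ be the closure of the set of these
subspaces. It is invariant under $GL(A')\times GL(X)\times GL(Y)$. We call a
member {\em split} if it has the form $\bigoplus_\alpha e_\alpha\otimes G_\alpha$
with $G_\alpha\subset X\otimes Y$.

\begin{theorem}[Splitting Theorem]\label{split}
Let $t\ge3$, and fix bases $(f_l)$ of $X$ and $(g_i)$ of $Y$. Let $h_\alpha\ge1$
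be numbers with $th_\alpha\in\mathbb Z$ and $\sum_\alpha(h_\alpha-1)=t-1$.
\begin{enumerate}
\item[(A)] Assume that all $h_\alpha$ are integers, or that exactly two of them
are not integers and $\max h_\alpha>2$. Then $\kl(A';X,Y)$ has a split member in
which each $G_\alpha$ is the realization of $\Lambda_t(h_\alpha)$.
\item[(B)] Assume that all $h_\alpha$ are integers, and let
$\bar v_1,\ldots,\bar v_t$ be non--zero vectors in $\langle f_1,f_2\rangle$. Then
we still get a member of $\kl(A';X,Y)$ if, for all $\alpha$ with $h_\alpha=1$, we
replace $G_\alpha$ by the span of the $\bar v_i\otimes g_i$.
\end{enumerate}
\end{theorem}

We shall also need to divide a collision in two.

\begin{lemma}\label{halves}
Let $X=X'\oplus X''$ and $Y=Y'\oplus Y''$ with $\dim X'=\dim Y'$. If
$G'\in\kl(A';X',Y')$ and $G''\in\kl(A';X'',Y'')$, then for each $\alpha$
$$G'\oplus G''\oplus e_\alpha\otimes(X'\otimes Y''\oplus X''\otimes Y')
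\in\kl(A';X,Y).$$
\end{lemma}

\begin{proof}
We may assume that $G',G''$ are of the form (\ref{G}), with vectors
$\delta'_i,\delta''_i$. Use the vectors $\lambda\delta'_i$ and
$e_\alpha+\lambda\delta''_i$, and let $\lambda\to0$.
\end{proof}

\subsection{Proof of the Splitting Theorem}
We use the following standard fact. Let $\lambda\in\C^*$ act on a vector space by
multiplying each basis vector by $\lambda^{\text{weight}}$, and let $Z$ be the
span of the basis vectors of weight $\le0$. If the coordinate projection maps a
subspace isomorphically onto $Z$, then this subspace tends to $Z$ as
$\lambda\to0$.

{\em Step 1.} Put $P=\{\alpha\mid h_\alpha>1\}$ and
$A_P=\langle e_\alpha\mid\alpha\in P\rangle$, and choose the $\delta_i\in A_P$
and $v_i\in X$ general. Then $G$ is the direct sum of the spaces
$e_\alpha\otimes\langle v_1\otimes w_1,\ldots,v_t\otimes w_t\rangle$,
$\alpha\notin P$, and of the spaces $U_i\otimes w_i$, where
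$$U_i=A_P\otimes v_i+\sum_{p\ne i}\C\,(\delta_p-\delta_i)\otimes v_p,\qquad
\dim U_i=|P|+t-1 .$$
For a vector $n=(n_\alpha)_{\alpha\in P}$ of integers between $1$ and $t$, let
$Z_n$ be the span of the $e_\alpha\otimes f_l$ with $\alpha\in P$,
$l\le n_\alpha$. We claim:
\begin{equation}\label{proj}
\text{if }\textstyle\sum(n_\alpha-1)=t-1,\text{ then $U_i$ projects
isomorphically onto }Z_n .
\end{equation}
Indeed, the projection is injective on $A_P\otimes v_i$. For fixed
$(\delta_i,v_i)$, the other $t-1$ generators of $U_i$ are general tensors of rank
one, chosen independently. As the tensors of rank one span $A_P\otimes X$, their
images complete the image of a basis of $A_P\otimes v_i$ to a basis of $Z_n$.

{\em Step 2.} Assume that all $h_\alpha$ are integers, and take $w_i=g_i$. Give
$e_\alpha$ the weight $-h_\alpha$, give $f_l$ the weight $\max\{l,2\}$, and $g_i$
the weight $0$. By (\ref{proj}), each $U_i$ tends to $Z_h$. The line $\C v_i$
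tends to the line spanned by the projection $\bar v_i$ of $v_i$ to
$\langle f_1,f_2\rangle$. This proves (B) for general $\bar v_i$, and hence for
all $\bar v_i$. Taking $\bar v_i=f_1$ gives the first case of (A).

{\em Step 3.} Assume that $h_\beta$ and $h_\gamma$ are the two non--integers,
with fractional parts $u/t$ and $(t-u)/t$, where $u\le t-u$. Then
$$Z_{\lceil h\rceil}=Z_{\lfloor h\rfloor}\oplus\C z_\beta\oplus\C z_\gamma,\qquad
z_\beta=e_\beta\otimes f_{\lceil h_\beta\rceil},\quad
z_\gamma=e_\gamma\otimes f_{\lceil h_\gamma\rceil}.$$
By (\ref{proj}), $U_i$ projects isomorphically onto both
$Z_{\lfloor h\rfloor}\oplus\C z_\beta$ and
$Z_{\lfloor h\rfloor}\oplus\C z_\gamma$. So its image in $Z_{\lceil h\rceil}$
meets $\langle z_\beta,z_\gamma\rangle$ in a line
$\C(z_\beta+\kappa_iz_\gamma)$ with $\kappa_i\ne0$. We show that the $\kappa_i$
are pairwise distinct.

By symmetry it is enough to see that $\kappa_1$ and $\kappa_2$ are different
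functions of the data. Put $\delta_3=\delta_1+\lambda\eta$ with
$0\ne\eta\in A_P$, and let $\lambda\to0$.

The limit of $U_2$ does not depend on $\eta$. It is spanned by $A_P\otimes v_2$,
by $(\delta_1-\delta_2)\otimes v_1$ and $(\delta_1-\delta_2)\otimes v_3$, and by
$t-3$ general tensors of rank one. Since $\max h_\alpha>2$, one of the spaces
$Z_{\lfloor h\rfloor}\oplus\C z_\beta$, $Z_{\lfloor h\rfloor}\oplus\C z_\gamma$
contains $e_\alpha\otimes\langle f_1,f_2,f_3\rangle$ for some $\alpha$. The
vectors $v_1,v_2,v_3$ have independent projections to
$\langle f_1,f_2,f_3\rangle$. So, as in Step 1, the limit of $U_2$ projects
isomorphically onto this space. Hence $\kappa_2$ has a limit in $\PP^1$ which is
independent of $\eta$.

The limit of $U_1$ is $U^0+\C\,\eta\otimes v_3$, where $U^0$ is spanned by
$A_P\otimes v_1$ and $t-2$ general tensors of rank one. As in Step 1, $U^0$
projects isomorphically onto $Z_{\lfloor h\rfloor}$. Since
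$\lceil h_\beta\rceil,\lceil h_\gamma\rceil\ge2$, the same argument shows that
$U^0+\langle e_\beta,e_\gamma\rangle\otimes v_3$ projects isomorphically onto
$Z_{\lceil h\rceil}$. So the limit of $\kappa_1$ takes every value as $\eta$ runs
through $\langle e_\beta,e_\gamma\rangle$. This proves $\kappa_1\ne\kappa_2$.

{\em Step 4.} Choose the basis
$$w_{2i-1}=g_i,\quad w_{2i}=g_i+g_{t-u+i}\quad(1\le i\le u),\qquad
w_{u+i}=g_i\quad(u<i\le t-u).$$
Give $e_\alpha\otimes f_l\otimes g_i$ the weight $-th_\alpha+t(l-1)+i$. The span
$Z$ of the basis vectors of weight $\le0$ is the split subspace described in (A),
and $\dim Z=\dim G$. It remains to show that $G$ projects injectively to $Z$.

This is clear for the summands with $\alpha\notin P$. If an element of
$\bigoplus U_i\otimes w_i$ projects to zero in $Z_{\lfloor h\rfloor}\otimes Y$,
then its image in $Z_{\lceil h\rceil}\otimes Y$ is
$\sum x_i(z_\beta+\kappa_iz_\gamma)\otimes w_i$ with $x_i\in\C$, and this image
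determines it. If it projects to zero in $Z$, then the first $u$ coordinates of
$\sum x_iw_i$ and the first $t-u$ coordinates of $\sum x_i\kappa_iw_i$ vanish.
This means
$$x_{2i-1}+x_{2i}=\kappa_{2i-1}x_{2i-1}+\kappa_{2i}x_{2i}=0\quad(i\le u),\qquad
\kappa_ix_i=0\quad(i>2u).$$
By Step 3, all $x_i$ vanish.\qed

\section{Non--defectivity}

\subsection{Formulation of the result}

\begin{theorem}[Non--defectivity Theorem]\label{main}
Let $a\le b\le c\le(a-1000)\,b$ be positive integers. Then
$$\dim\sigma_r=\min\{r(a+b+c-2),\,abc\}\qquad\text{for all }r\ge1 .$$
In particular, a general tensor in $\C^a\otimes\C^b\otimes\C^c$ has rank
$\lceil abc/(a+b+c-2)\rceil$.
\end{theorem}

\begin{corollary}
For these formats, a general tensor of rank $r\le abc/d-1$ is a sum of $r$
tensors of rank one in only one way, up to order.
\end{corollary}

\begin{proof}
A.~Massarenti and M.~Mella \cite{MM} proved that an irreducible non--degenerate
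variety of dimension $n$ in $\PP^N$ is $r$--identifiable if its Gauss map is
non--degenerate, $(r+1)(n+1)\le N+1$, and its $(r+1)$-st secant variety has the
expected dimension. The Segre variety is smooth and not linear, so its Gauss map
is non--degenerate.
\end{proof}

The proof of the theorem occupies the rest of the paper. By Terracini's Lemma,
$\dim\sigma_r$ is the dimension of the sum of the spaces
$$T_{u,v,w}=A\otimes v\otimes w+u\otimes B\otimes w+u\otimes v\otimes C$$
for $r$ general triples $(u,v,w)$. Each of these spaces has dimension $d$. It is
therefore enough to treat $r=\lfloor abc/d\rfloor$ and $r=\lceil abc/d\rceil$. We
fix one of these values and put
$$\tau=bc/d,\qquad\varepsilon=abc-rd .$$
Then $|r-a\tau|<1$ and $|\varepsilon|<d$. Moreover, (\ref{hyp}) gives $a\ge1001$,
and $\tau\ge b/3>333$. We write $\varepsilon=\varepsilon_1+\ldots+\varepsilon_a$
with $\varepsilon_\alpha\in\{\lfloor\varepsilon/a\rfloor,
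\lceil\varepsilon/a\rceil\}$. No two of the $\varepsilon_\alpha$ have opposite
signs.

\subsection{Reduction to the slices}\label{red}
Let $e_1,\ldots,e_a$ be a basis of $A$, with indices taken modulo $a$, and let
$A_\rho=\langle e_\alpha\mid\alpha\ne\rho\rangle$.

\begin{proposition}\label{slices}
Let $t_1+\ldots+t_a=r$ with $0\le t_\rho<b$. For each $\rho$, let
$X_\rho\subset B$ and $Y_\rho\subset C$ be subspaces of dimension $t_\rho$, and
let $G^\rho=\bigoplus_{\alpha\ne\rho}e_\alpha\otimes G^\rho_\alpha$ be a split
member of $\kl(A_\rho;X_\rho,Y_\rho)$. Assume that, for each $\alpha$,
\begin{equation}\label{load}
\sum_{\rho\ne\alpha}\dim G^\rho_\alpha=(b-t_\alpha)(c-t_\alpha)-\varepsilon_\alpha
\end{equation}
and the natural map
\begin{equation}\label{slice}
\bigoplus_{\rho\ne\alpha}G^\rho_\alpha\longrightarrow
(B/X_\alpha)\otimes(C/Y_\alpha)
\end{equation}
is injective or surjective. Then $\dim\sigma_r=\min\{rd,abc\}$.
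\end{proposition}

\begin{proof}
Fix $\rho$, put $t=t_\rho$, and consider data $\delta_i,v_i,w_i$ as in (\ref{G}).
Let $u_i=e_\rho+\lambda\delta_i$. The sum of the $T_{u_i,v_i,w_i}$ contains
$$u_p\otimes v_p\otimes w_i-u_i\otimes v_p\otimes w_i
=\lambda\,(\delta_p-\delta_i)\otimes v_p\otimes w_i .$$
So its limit for $\lambda\to0$ contains
$e_\rho\otimes(X_\rho\otimes C+B\otimes Y_\rho)\oplus G$. This space has
dimension $t(b+c-t)+t(a+t-2)=td$ and therefore is the limit. Now let $G$ tend to
$G^\rho$, and do the same for every $\rho$. By semicontinuity, $\dim\sigma_r$ is
at least the dimension of
$$\bigoplus_\alpha e_\alpha\otimes\Big(X_\alpha\otimes C+B\otimes Y_\alpha
+\sum_{\rho\ne\alpha}G^\rho_\alpha\Big).$$
This space has codimension
$\sum\max\{\varepsilon_\alpha,0\}=\max\{\varepsilon,0\}$.
\end{proof}

We shall construct the $G^\rho$ in abstract spaces $X_\rho,Y_\rho$ and embed
these generally into $B$ and $C$. The embeddings, together with the vectors
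$\bar v_i$ where Theorem \ref{split}\,(B) is used, vary in an irreducible family,
and the condition on (\ref{slice}) is open. So we may verify it for each $\alpha$
separately, with a special choice depending on $\alpha$. Note that general
embeddings induce general, independent linear maps $X_\rho\to B/X_\alpha$ and
$Y_\rho\to C/Y_\alpha$ for $\rho\ne\alpha$. They carry realizations of diagrams
of height at most $b-t_\alpha$ and width at most $c-t_\alpha$ to general
realizations.

\subsection{Distribution of the conditions}
To achieve (\ref{load}) with at most two non--integers in each application of the
Splitting Theorem, we use the following lemma.

Let $0<\sigma\le1/30$, and let $y\ge1/\sigma$ and $k\ge2/\sigma$ be integers.
Consider matrices with $N$ rows and $a$ columns. Suppose we are given integers
$y_j\in\{y,y+1\}$ and $k_j\in[k,k+3]$ for each row $j$, and an integer $D_\alpha$
for each column $\alpha$, such that $\sum D_\alpha=\sum y_jk_j$. Put
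$$\mu_\alpha=D_\alpha\Big/\sum\nolimits_jy_j .$$
Let $\Phi$ be a set of {\em forbidden} positions, and let $j_1,\ldots,j_{a-1}$ be
distinct rows such that the {\em links} $(j_\alpha,\alpha)$ and
$(j_\alpha,\alpha+1)$ are not forbidden. Forbidden positions and links are called
{\em fixed}, and all other positions {\em free}.

\begin{lemma}\label{dist}
Assume that
\begin{enumerate}
\item[(a)] each column has at most $\sigma N$ fixed positions;
\item[(b)] in each row, the sum of the $\mu_\alpha$ over the fixed positions is
at most $\sigma k$;
\item[(c)] $D_\alpha\ge(y+1)/\sigma$ for all $\alpha$.
\end{enumerate}
Then there is a matrix $(z_{j\alpha})$ with $\sum_\alpha z_{j\alpha}=k_j$ and
$\sum_jy_jz_{j\alpha}=D_\alpha$, which vanishes on $\Phi$ and satisfies
$$\lfloor(1-25\sigma)\mu_\alpha\rfloor\le z_{j\alpha}\le
\lceil(1+25\sigma)\mu_\alpha\rceil$$
elsewhere. All $y_jz_{j\alpha}$ are integers, and $z_{j\alpha}$ is an integer
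unless $(j,\alpha)$ is a link.
\end{lemma}

\begin{proof}
We use Baranyai's rounding lemma \cite{Bar}: the entries of a real matrix can be
rounded up or down so that every row sum and every column sum is also rounded up
or down.

Start with the entry $0$ on $\Phi$, with $\lceil\mu_\alpha\rceil-1$ at
$(j_\alpha,\alpha)$ and $\lceil\mu_{\alpha+1}\rceil$ at $(j_\alpha,\alpha+1)$,
and with $\lambda_j\mu_\alpha$ at the free positions, where $\lambda_j$ is chosen
to give the row sum $k_j$. As $\sum\mu_\alpha\in[k,k+3]$, condition (b) yields
$$|\lambda_j-1|\le\frac{3+\sigma k+1}{(1-\sigma)k}\le3.2\,\sigma .$$
By (a) and (c), the weighted sum $\sum_jy_jz_{j\alpha}$ differs from $D_\alpha$
by at most
$$3.2\,\sigma D_\alpha+\sigma N(y+1)\mu_\alpha+(y+1)\le5.3\,\sigma D_\alpha .$$

Let $J$ be the set of rows with the more frequent weight $y'\in\{y,y+1\}$, so
that $|J|\ge N/2$. Round the submatrix formed by the other rows. This keeps the
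row sums and changes each weighted column sum by at most
$y+1\le\sigma D_\alpha$. Put $R_\alpha=D_\alpha-\sum_{j\notin J}y_jz_{j\alpha}$,
and let $\varphi_\alpha\in[0,y'-1]$ be the residue of $R_1+\ldots+R_\alpha$
modulo $y'$. Then $\varphi_0=\varphi_a=0$, and the numbers
$$n_\alpha=(R_\alpha-\varphi_\alpha+\varphi_{\alpha-1})/y'$$
are integers with sum $\sum_{j\in J}k_j$. They satisfy
$$\Big|n_\alpha-\sum_{j\in J}z_{j\alpha}\Big|\le7.3\,\sigma D_\alpha/y
\le7.6\,\sigma N\mu_\alpha .$$

Remove these differences by transfers from columns with a surplus to columns with
a deficit. Spread each transfer evenly over the rows of $J$ in which both
positions are free; there are at least $(\frac12-2\sigma)N\ge0.43\,N$ such rows.
An entry in column $\alpha$ changes by at most $18\,\sigma\mu_\alpha$ in total.
Now round the rows in $J$, which keeps their row sums and the column sums
$n_\alpha$.

At this point the matrix is integral, with weighted column sums
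$D_\alpha-\varphi_\alpha+\varphi_{\alpha-1}$. Finally, in each row $j_\alpha$
move the amount $\varphi_\alpha/y_{j_\alpha}\le1$ from column $\alpha+1$ to
column $\alpha$. The weighted column sums become $D_\alpha$, and the entry at a
link in column $\alpha$ lies between $\lceil\mu_\alpha\rceil-1$ and
$\lceil\mu_\alpha\rceil$.
\end{proof}

In the applications, the relation $\sum D_\alpha=\sum y_jk_j$ will follow from
the identity
\begin{equation}\label{ident}
(b-t_\alpha)(c-t_\alpha)-(r-t_\alpha)-\varepsilon_\alpha
=t_\alpha(t_\alpha-1)+\Big(\frac ra-t_\alpha\Big)(b+c-2)
+\Big(\frac\varepsilon a-\varepsilon_\alpha\Big),
\end{equation}
in which the last two terms sum to zero over $\alpha$.

\subsection{Proof of the Non--defectivity Theorem for $d>5b/2$}
Put $t=\lfloor r/a\rfloor\ge332$ and choose $t_\rho\in\{t,t+1\}$ with sum $r$. We
write
$$m_\alpha=b-t_\alpha,\qquad\theta=c/r,\qquad E=r-c,\qquad k_0=ab-r-(a+b-2).$$
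By (\ref{hyp}) we have $ab-d\ge998\,b$. Hence
$|\varepsilon_\alpha|\le b\le4t$, and
\begin{equation}\label{E}
E\ge\frac{c(ab-d)}d-1\ge900(t+1),\qquad
k_0\ge\frac{(a+b-2)(ab-d)}d-1\ge1990 .
\end{equation}
The $m_\alpha$ take at most two consecutive values, and their sum is
$a+b-2+k_0\ge2a+1988$. So all of them are at least $2$, and at least $1000$ of
them are at least $3$. From $c>5\tau/2$ we get
\begin{equation}\label{width}
(t+1)/(c-t_\alpha)<0.7 .
\end{equation}

We shall find numbers $h_{\rho\alpha}$, $\alpha\ne\rho$, to which Theorem
\ref{split}\,(A) applies for each $\rho$, so that $G^\rho_\alpha$ realizes
$\Lambda_{t_\rho}(h_{\rho\alpha})$. We then have to check (\ref{load}), and
(\ref{boxc}) with $m=m_\alpha$, $n=c-t_\alpha$, $L=t+1$. The diagrams in the
$\alpha$-th slice have $r-t_\alpha=n+E$ columns altogether. Lemma \ref{dist} is
used with
$$\sigma=1/100,\qquad N=a,\qquad y_\rho=t_\rho,\qquad j_\alpha=\alpha+2 .$$

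\subsubsection{Assume that $\theta\le0.65$}
From $(ab-r)c=r(a+b-2)+\varepsilon$ and $|\varepsilon|<3c$ we see that the mean
of the $m_\alpha$ is at least $1.99/\theta$. Thus $m_\alpha\ge3$, and
$m_\alpha\ge13$ if $\theta\le1/7$. Moreover,
\begin{equation}\label{bc}
b+c\le(t+1)(t-104).
\end{equation}
Indeed, if $c<10b$, then $b+c<33\tau\le34(t+1)$. If $c\ge10b$, then
$t\ge0.83\,b$, so $t-104\ge0.72\,b$, while
$b+c\le1.1\cdot0.65\,r\le0.72\,b(t+1)$.

Forbid the positions $(\rho,\rho)$ and $(\rho,\rho+1)$, and put $k=t-3$,
$k_\rho=t_\rho-3$,
$$D_\alpha=m_\alpha(c-t_\alpha)-(r-t_\alpha)-\varepsilon_\alpha-2t_{\alpha-1}.$$
By (\ref{ident}) and (\ref{bc}), $100(t+1)\le D_\alpha\le2t^2$, so that
$\mu_\alpha\le2t/a$. Each row and each column has at most four fixed positions.
Hence Lemma \ref{dist} applies. Put $h_{\rho,\rho+1}=3$, and
$h_{\rho\alpha}=1+z_{\rho\alpha}$ for $\alpha\ne\rho,\rho+1$. Then the hypotheses
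of Theorem \ref{split}\,(A) and (\ref{load}) hold.

As $m_\alpha\ge3$ and $|\varepsilon_\alpha|\le4t$, we have
$D_\alpha\le m_\alpha c-r$, that is, $\mu_\alpha\le m\theta-1$. So all columns in
the $\alpha$-th slice have height at most
$$\max\{3,\ \tfrac54m\theta+\tfrac34\}.$$
If $\theta\le1/7$, this is at most $m/4$, and (\ref{boxc}) follows from
(\ref{width}).

Let $\theta>1/7$. The heights are integers not exceeding
$\max\{3,\frac56m+\frac34\}$. Hence they are at most $m$, full columns occur only
if $m\le4$, and all other columns have height at most $10m/11$. It remains to see
that $n-F\ge11(t+1)$. For $F=0$ this follows from $c>r/7\ge143\,t$. For $F>0$,
counting cells gives $(m-1)F+n+E\le mn-\varepsilon_\alpha$. So
$3(n-F)\ge E+\varepsilon_\alpha$, and we conclude by (\ref{E}).

\subsubsection{Assume that $\theta>0.65$}
Here we distribute the missing cells. For each $\rho$ choose an index
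$\rho^*\notin\{\rho,\rho-1,\rho-2\}$ with $m_{\rho^*}\ge3$. There are at least
$997$ candidates, so by always taking a least used one we use no index more than
$\lceil a/997\rceil$ times. Forbid the positions $(\rho,\rho)$ and
$(\rho,\rho^*)$, and put
$$k_\rho=k=k_0,\qquad D_\alpha=m_\alpha E+\varepsilon_\alpha .$$
Then $\sum D_\alpha=(ab-r)(r-c)+\varepsilon=rk_0$. By (\ref{E}),
$|\varepsilon_\alpha|\le E/200$. So condition (c) of Lemma \ref{dist} holds, and
any two $D_\alpha$ differ by a factor less than $2$. Hence
$\mu_\alpha\le2k_0/a$, which gives (b). Condition (a) holds since
$3+\lceil a/997\rceil\le a/100$.

Put $h_{\rho\alpha}=m_\alpha-z_{\rho\alpha}$. Fix $\alpha$, and let
$$\delta=\max\{1,\lfloor\tfrac34\mu_\alpha\rfloor\},\qquad
\Delta=\lceil\tfrac54\mu_\alpha\rceil .$$
From $\mu_\alpha<\frac43(\delta+1)$ we get $\Delta\le4\delta$. From
$\mu_\alpha\le0.35\,m+0.004$ and $m\ge2$ we get $\Delta\le2m/3$. In particular
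$h_{\rho\alpha}\ge m-\Delta\ge1$. Furthermore $h_{\rho\rho^*}\ge3$ and
$\sum_{\alpha\ne\rho}(h_{\rho\alpha}-1)=t_\rho-1$. So Theorem \ref{split}\,(A)
applies, and (\ref{load}) holds by the choice of $D_\alpha$.

Each of the $n+E-F$ columns which are not full lacks between $\delta$ and
$\Delta$ cells, and together they lack $D_\alpha$ cells. Therefore
$$n-F\ge\frac{D_\alpha}\Delta-E=\frac{(m-\Delta)E+\varepsilon_\alpha}\Delta
\ge\frac{mE}{13\,\delta}\ge\frac{m(t+1)}\delta .$$
This is (\ref{boxc}) with $H=m-\delta$.

In both cases, Theorem \ref{box} and Proposition \ref{slices} give the
assertion.\qed

\subsection{Proof of the Non--defectivity Theorem for $d\le5b/2$}
In this range the diagrams used above may be almost as wide as the slices. We
therefore divide each collision in two by Lemma \ref{halves}, and keep some
slices free of points to receive the mixed terms. The hypothesis gives
$c\le3b/2$ and
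\begin{equation}\label{sizes}
\tau\ge400,\qquad 2\tau\le c\le2.5\,\tau,\qquad b\ge\tfrac53\tau,\qquad
4\tau\le b+c\le5\tau .
\end{equation}

{\em Step 1: the clusters.} Divide $1,\ldots,a$ into $\lceil a/6\rceil$ {\em
blocks} of consecutive indices, each of length $6$ or $5$. At most five blocks
have length $5$. Call the last index of each block {\em empty}, and put
$t_\rho=0$ for these indices. Distribute $r$ as evenly as possible over the other
indices, so that for them
$$1.197\,\tau\le t_\rho\le1.204\,\tau .$$
Split each such $t_\rho$ as evenly as possible into two parts, called {\em
clusters}, and split $X_\rho$ and $Y_\rho$ accordingly. There are $N\ge1666$
clusters. Their sizes $y_j$ take values in some set $\{y,y+1\}$, where
$y=\min y_j$, and
$$0.597\,\tau\le y_j\le0.604\,\tau .$$

In each block, assign to the indices $\alpha$ distinct clusters $J(\alpha)$ of
that block, and call the remaining clusters {\em spare}. A block of length $6$
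has four spare clusters, and a block of length $5$ has three. Put
$j_\alpha=J(\alpha+10)$ for $1\le\alpha<a$. This cluster belongs neither to the
block of $\alpha$ nor to that of $\alpha+1$.

{\em Step 2: the distribution.} For each non--empty $\rho$, we put the mixed term
$X'\otimes Y''\oplus X''\otimes Y'$ of Lemma \ref{halves} into the slice of the
empty index of its block. Let $M_\alpha$ be the total dimension of the mixed
terms in the $\alpha$-th slice. It lies between $2.85\,\tau^2$ and $3.65\,\tau^2$
if $\alpha$ is empty, and it is zero otherwise. Put
$$D_\alpha=(b-t_\alpha)(c-t_\alpha)-(r-t_\alpha)-\varepsilon_\alpha-M_\alpha
-2y_{j_\alpha},$$
omitting the last term for $\alpha=a$. Put $k_j=y_j-3$ for the clusters
$j_\alpha$, and $k_j=y_j-1$ for the others, and let $k=y-3$. By (\ref{ident}),
$\sum D_\alpha=\sum y_jk_j$.

Since $bc=\tau d$, the number $D_\alpha$ differs from
$t_\alpha^2-(t_\alpha-\tau)(b+c)-M_\alpha$ by at most $4\tau\le0.01\,\tau^2$. So
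(\ref{sizes}) yields
$$0.3\,\tau^2\le D_\alpha\le2.2\,\tau^2,\qquad\text{and}\quad
D_\alpha\le0.7\,\tau^2\ \text{ if $\alpha$ is not empty}.$$

For each cluster, forbid its own index $\rho$ and the empty index of its block.
For a spare cluster, forbid also the empty indices of the next seven blocks, in
cyclic order. A column then has at most $10+28+2\le N/30$ fixed positions. As
$r\ge1000\,\tau$, the sum of the $\mu_\alpha$ over the fixed positions of a row
is at most
$$(0.7+8\cdot2.2)\,\tau/1000\le k/30 .$$
So Lemma \ref{dist} applies with $\sigma=1/30$.

For a cluster $j$ of the index $\rho$ and $\alpha\ne\rho$, put
$h_{j\alpha}=3+z_{j\alpha}$ if $j=j_\alpha$, and $h_{j\alpha}=1+z_{j\alpha}$
otherwise. Apply Theorem \ref{split}\,(B) to the spare clusters and Theorem
\ref{split}\,(A) to the others, and join the two clusters of each index by Lemma
\ref{halves}. The resulting spaces $G^\rho$ satisfy (\ref{load}). The diagrams
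$\Lambda_{y_j}(h_{j\alpha})$ have height at most $4+2\mu_\alpha\le0.015\,\tau$
and width at most $0.604\,\tau$.

It remains to check the condition on (\ref{slice}). As explained in section
\ref{red}, we may specialize for each $\alpha$ separately. We take
$\bar v_i=f_1$ unless stated otherwise.

{\em Step 3: $\alpha$ is not empty.} The clusters give general realizations of
their diagrams in $(B/X_\alpha)\otimes(C/Y_\alpha)$. Since
$b-t_\alpha\ge0.46\,\tau$ and $c-t_\alpha\ge0.79\,\tau$, there are no full
columns and (\ref{boxc}) holds. So Theorem \ref{box} applies.

{\em Step 4: $\alpha$ is empty.} For each of the four or five other indices
$\rho$ in the block of $\alpha$ we have
$$G^\rho_\alpha=X'\otimes Y''\ \oplus\ X''\otimes Y'\ \oplus\ f'\otimes Y'\
\oplus\ f''\otimes Y'',$$
where $f'\in X'$ and $f''\in X''$ are the first basis vectors. This space
contains $\langle f',f''\rangle\otimes Y_\rho$. Let $B_0\subset B$ be the span of
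these vectors $f',f''$, of which there are at most ten. For each such vector $f$
we need $c-t_\rho$ further vectors to fill $f\otimes C$, hence at most
$13.1\,\tau$ vectors in total.

The seven preceding blocks contain at least $23$ spare clusters, of total size at
least $13.7\,\tau$. For each of them $h_{j\alpha}=1$, so it contributes the span
of the $\bar v_i\otimes g_i$. We may choose each $\bar v_i\in\{f_1,f_2\}$ freely,
and we may prescribe the images of $f_1,f_2$ in $B$. We use these clusters one
after the other to fill the spaces $f\otimes C$ one after the other. Since
$y_j<c-t_\rho$, no cluster is needed for more than two of them. If the last
cluster is only partly used, we give its remaining $g_i$ the vector
$\bar v_i=f_2$ and send $f_2$ to a general vector of $B$. The embeddings into $C$
being general, the vectors used so far, together with bases of the spaces
$\langle f',f''\rangle\otimes Y_\rho$, form a basis of $B_0\otimes C$.

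In $(B/B_0)\otimes C$ there remain the rectangles $(X'/\C f')\otimes Y''$ and
$(X''/\C f'')\otimes Y'$, the rest of the last spare cluster, and the diagrams of
the unused clusters from other blocks. These are general realizations of diagrams
of height and width at most $0.604\,\tau$. Since $\dim B/B_0\ge1.6\,\tau$ and
$c\ge2\tau$, they have maximal rank by Theorem \ref{box}. Hence (\ref{slice}) is
injective or surjective, and Proposition \ref{slices} completes the proof.\qed

\end{document}
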